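\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\fp}{\mathfrak p}
\newcommand{\cO}{\mathcal O}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\pr}{pr}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}
\title[Regular foliations in higher rank]{Regular foliations on compact quotients of bounded symmetric domains of higher rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a compact quotient of an irreducible bounded symmetric domain of rank at least two carries no regular holomorphic foliation, in any codimension. As a consequence, such a domain has no holomorphic submersion onto a manifold of smaller positive dimension that is equivariant under a cocompact lattice. The proof reduces the question to the positivity of Schubert classes in the compact dual.
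\end{abstract}
\maketitle

\section{Introduction}

All manifolds and bundles in this paper are complex, and cohomology has complex coefficients. A \emph{regular foliation} on a manifold $X$ of dimension $n$ is an integrable holomorphic subbundle $F\subset T_X$ of rank $0<k<n$. We write $N=T_X/F$ for its normal bundle and $m=n-k$ for its codimension.

A basic problem is to decide which compact K\"ahler manifolds carry such foliations. Brunella \cite{Bru} studied the case of surfaces. Lo Bianco and Pereira \cite{LP} treated homogeneous manifolds, and proved that every regular foliation on a rational homogeneous variety is a locally trivial fibration. In particular there is none on an irreducible Hermitian symmetric space of compact type.

We consider the dual spaces, that is, the compact quotients $X=\Gamma\backslash D$ of a bounded symmetric domain $D$. Here the known results concern foliations with additional structure. Liu \cite{Liu} excluded regular fibrations on two-dimensional ball quotients. Koziarz and Mok \cite{KM} determined the $\Gamma$-equivariant holomorphic submersions from $D$ to a ball. Touzet \cite{Tou} described codimension one foliations with pseudoeffective conormal bundle. To our knowledge the problem has remained open for foliations of arbitrary codimension with no given transverse structure. We settle it for all irreducible domains of rank at least two. They are listed in Table \ref{tab}, together with the compact dual $\check D$, its index $\iota$, and an integer $b$ described in Section \ref{ss:not}.

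\begin{table}[h]
\caption{Irreducible bounded symmetric domains of rank $\ge2$.}\label{tab}
\begin{tabular}{|l||l|c|c|c|}
\hline
$D$&$\check D$&$n$&$\iota$&$b$\\ \hline
$\mathrm I_{p,q}$, $2\le p\le q$, $q\ge3$&$\Gr(p,p+q)$&$pq$&$p+q$&$2$\\
$\mathrm{II}_r$, $r\ge5$&spinor variety&$r(r-1)/2$&$2r-2$&$3$\\
$\mathrm{III}_r$, $r\ge3$&Lagrangian Grassmannian&$r(r+1)/2$&$r+1$&$2$\\
$\mathrm{IV}_n$, $n\ge3$&quadric&$n$&$n$&--\\
$\mathrm V$&$E_6/P_1$&$16$&$12$&$4$\\
$\mathrm{VI}$&$E_7/P_7$&$27$&$18$&$5$\\ \hline
\end{tabular}
\end{table}

\begin{theorem}\label{thm:1}
Let $D$ be an irreducible bounded symmetric domain of rank at least two, and let $\Gamma\subset\operatorname{Aut}(D)$ be a torsion-free cocompact lattice. Then $X=\Gamma\backslash D$ carries no regular foliation.
\end{theorem}

Irreducibility is necessary, since the factors of a product of domains define foliations. The case of rank one is not treated here.

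On the compact dual the normal bundle is globally generated, and Bott's vanishing theorem gives the result at once. On $X$ this fails: outside type IV, Bott's theorem only says that $c_1(N)=0$. Our second result shows that this condition is very restrictive, even without integrability.

\begin{theorem}\label{thm:2}
Let $X$ be as in Theorem \ref{thm:1}, with $D$ not of type IV. If $F\subset T_X$ is a subbundle of rank $0<k<n$ with $c_1(T_X/F)=0$, then $k\le b$. In type III we have $k=1$.
\end{theorem}

Applying Theorem \ref{thm:1} to a torsion-free subgroup of finite index, we can replace the ball in \cite{KM} by an arbitrary target:

\begin{corollary}
Let $D$ be as above, and let $\Gamma$ be a cocompact lattice acting holomorphically on a manifold $M$ with $0<\dim M<\dim D$. Then there is no $\Gamma$-equivariant holomorphic submersion $D\to M$.
\end{corollary}

Theorem \ref{thm:2} is proved in Section \ref{sec:large}. We associate with each fiber of $F$ a subvariety of $\check D$, and show that its class involves only smooth Schubert varieties. This determines the fiber, and contradicts a unitarity bound. The subvariety is the one used by Bryant \cite{Bry} and Hong \cite{Hong}, and the degeneration that we apply to it is in the spirit of \cite{Bri}. The remaining ranks are excluded in Section \ref{sec:small}, and type IV in Section \ref{sec:quad}. The idea of combining Whitney's formula with Hirzebruch proportionality comes from \cite{KM}, where it is adapted from \cite{Fed}.

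\section{Preliminaries}

\subsection{Notation: roots and Schubert varieties}\label{ss:not}
We write $D=G/K$ and $\check D=G_\C/P$, with $G_\C$ simply connected, and $\mathfrak g_\C=\fp^+\oplus\mathfrak k_\C\oplus\fp^-$. Our statements may be checked on a finite \'etale cover of $X$, so we assume $\Gamma\subset G$. Let $\Delta$ be the set of simple roots, $\alpha_0$ the noncompact one, $\varpi_j$ the fundamental weights and $\rho$ their sum. Let $\Phi$ be the poset of roots of $\fp^+$. The Schubert varieties of $\check D$ correspond to the lower ideals of $\Phi$.

Let $J\subset\Delta$ be a connected subdiagram containing $\alpha_0$. The roots of $\Phi$ supported on $J$ form a lower ideal $\Phi_J$, with a unique maximal element $\theta_J$. The corresponding Schubert variety $Y_J$ is homogeneous. Its tangent space is the span $\fp_J^+$ of the root spaces of $\Phi_J$, and its index is
\[
\iota_J=\langle\rho,\theta_J^\vee\rangle+1=\sum_{\beta\in\Phi_J}\langle\beta,\alpha_0^\vee\rangle .
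\]
We have $\iota_J<\iota$ for $J\ne\Delta$. We denote by $\partial J$ the set of nodes outside $J$ that are adjacent to $J$.

\begin{remark}\label{rem:path}
Suppose that a node $i\in J$ occurs in no root of $\Phi_J$ other than $\theta_J$. The sum of the simple roots along the path from $\alpha_0$ to $i$ lies in $\Phi_J$, so it equals $\theta_J$. Hence $J$ is this path, it is of type A, and $Y_J$ is a linear space.
\end{remark}

Outside type IV, there is a single Schubert variety of each dimension $j<b$. In types I, II, V, VI, the paths starting at $\alpha_0$ fork after $b-1$ nodes, giving two paths $J_1,J_2$ with $b$ nodes. The linear spaces $Y_{J_1},Y_{J_2}$ are the only Schubert varieties of dimension $b$, and $Y_{J_1\cup J_2}$ is a quadric of dimension $2b$. In type III the only path of type A starting at $\alpha_0$ is $\{\alpha_0\}$.

\subsection{Invariant forms}
The $G$-invariant forms on $D$ give a subalgebra $A^\bullet\subset H^\bullet(X)$ with $A^j\cong H^{2j}(\check D)$. Under this isomorphism the Chern classes of $\Omega:=\Omega_X$ correspond to those of $T_{\check D}$, and integrals agree up to a positive constant. The hyperplane class corresponds to a K\"ahler form $h$ with $c_1(\Omega)=\iota h$. For $\alpha\in H^{j,j}(X)$ we set
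\[
\deg\alpha=\int_X\alpha h^{n-j}\Big/\int_Xh^n .
\]
The degree of a bundle is that of its first Chern class.

By Kostant \cite{Kos}, there is a multiplicity-free decomposition into irreducible $K$-modules
\[
\Lambda^j\fp^+=\bigoplus\nolimits_{Y}\Lambda_Y,
\]
indexed by the Schubert varieties of dimension $j$. The module $\Lambda_Y$ is generated by the wedge of the root vectors in the ideal of $Y$. The class $\sigma_Y\in A^j$ dual to $[Y]$ in the Schubert basis is a positive multiple of the form $\xi\mapsto\|\xi_Y\|^2$, where $\xi_Y$ is the component of $\xi$ in $\Lambda_Y$. This form is an average of decomposable positive forms, so it is strongly positive. We abbreviate $\sigma_i=\sigma_{Y_{J_i}}$; thus $h^b=\sigma_1+\sigma_2$.

A class in $A^\bullet$ is \emph{effective} if it is a nonnegative combination of the $\sigma_Y$. Products of effective classes are effective. The Schur classes $s_\lambda(\Omega)$ are effective, because $T_{\check D}$ is globally generated. Our convention for Segre classes is $s(V)=c(V^*)^{-1}$, and we put $S_j=\deg s_j(\Omega)$.

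\begin{lemma}\label{lem:segre}
For $1\le j\le n$ the following hold:
\begin{enumerate}
\item $\int_X s_j(\Omega)\,a>0$ for every nonzero effective $a\in A^{n-j}$;
\item $S_j\le\dfrac{\iota(n+j-1)}{nj}\,S_{j-1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a unit covector $v$, let $\Theta_v$ be the $(1,1)$-form obtained by evaluating the curvature of $\Omega$ on $v$. It is semipositive, has trace $\iota$ with respect to $h$, and is positive definite for general $v$ (see \cite{Mok}). Integration over the fibers of the projectivization shows that $s_j(\Omega)$ is $\binom{n+j-1}{j}$ times the average of $\Theta_v^j$. This gives (1). Newton's inequalities give $\Theta_v^jh^{n-j}\le(\iota/n)\,\Theta_v^{j-1}h^{n-j+1}$, and (2) follows.
\end{proof}

\subsection{The other cohomology classes}
For an element $x$ of the real Cartan subalgebra, dominant for $K$, let $R^\pm(x)$ be the number of $\beta\in\Phi$ with $\pm\beta(x)>0$. The roots counted by $R^+$ form an upper ideal, and those counted by $R^-$ a lower ideal.

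We use the theorem of Vogan and Zuckerman \cite{VZ} in the following form. The space $H^\bullet(X)$ is a sum of contributions indexed by such elements $x$, and $x=0$ contributes $A^\bullet$. The contribution of $x$ lies in bidegrees $(R^++i,R^-+i)$, $i\ge0$. For $i=0$ its harmonic forms take values in the irreducible $K$-module dual to the one generated by the wedge of the root vectors of $\fp^+\oplus\fp^-$ that are positive on $x$.

If $R^-=0$, the roots of $\Phi$ vanishing on $x$ form the empty set or some $\Phi_J$. Therefore:

\begin{corollary}\label{cor:holo}
For $0<k<n$, every holomorphic section of $\Omega^{n-k}=\Lambda^kT_X\otimes K_X$ takes values in the sum of the subbundles $\Lambda_{Y_J}\otimes K_X$ with $\dim Y_J=k$.
\end{corollary}

\begin{lemma}\label{lem:hodge}
We have $H^{j,j}(X)=A^j$ in the following cases:
\begin{enumerate}
\item $j=1$, and $D$ is not of type IV;
\item $j=2$, and $D$ is of type II, or of type $\mathrm I_{p,q}$ with $p\ge3$ and $q\ge4$;
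\item $j\le3$ in type V, and $j\le5$ in type VI.
\end{enumerate}
\end{lemma}

\begin{proof}
We must exclude the existence of $x$ with $1\le R:=R^+=R^-\le j$.

In type I the values $\beta(x)$ form a $p\times q$ matrix $(a_i-a'_l)$. If it has a zero column then all the $a_i$ are equal, so $R\ge p$. Similarly, a zero row gives $R\ge q$. For $R=1$ there is a zero column. For $R=2$ and $q\ge4$, either there is a zero column, or $q=4$ and the nonzero entries lie in the first and last rows. In the latter case there is a zero row, because $p\ge3$.

In type II with $R\le2$, the element $x$ vanishes on $e_2+e_3$, $e_2+e_4$, $e_3+e_4$, $e_1+e_4$, and on $e_2+e_l$ for $l\ge5$. In type III with $R=1$, it vanishes on all $e_2+e_l$. In both cases $x=0$.

In types V and VI, the element $x$ vanishes on the roots of $\Phi$ of heights $4,\dots,8$ and $6,\dots,12$, respectively. Every compact simple root is a difference of two of these, so again $x=0$.
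\end{proof}

\subsection{Bott's vanishing theorem}
Let $F$ be a regular foliation, and put $\nu_j=c_j(N^*)$. By \cite{Bott,BB}, the class $\nu_j$ is represented by a form in the ideal generated by $\Lambda^jN^*$. Hence:
\begin{enumerate}
\item[(B1)] every homogeneous polynomial in the $\nu_j$ of degree greater than $m$ vanishes;
\item[(B2)] $\nu_j\wedge\omega=0$ in cohomology, for $j\ge1$ and $\omega\in H^0(X,\det N^*)$.
\end{enumerate}

\section{Subbundles with numerically trivial normal determinant}\label{sec:large}

This section contains the proof of Theorem \ref{thm:2}. We assume that $D$ is not of type IV.

\subsection{The support of a tangent subspace}

\begin{definition}
The \emph{support} of a $k$-dimensional subspace $W\subset\fp^+$ is the set $\supp W$ of Schubert varieties $Y$ such that $\Lambda^kW$ has a nonzero component in $\Lambda_Y$.
\end{definition}

Let $\overline W\subset\check D$ be the closure of the orbit of the origin under $\exp W$. The decomposition of $\Lambda^kT_{\check D}$ is $G_\C$-invariant, so the form $\sigma_Y$ vanishes on $\overline W$ if and only if $Y\notin\supp W$. Therefore
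\[
[\overline W]=\sum_{Y\in\supp W}m_Y[Y],\qquad m_Y>0 .
\]

\begin{lemma}\label{lem:conn}
Assume that every member of $\supp W$ is of the form $Y_J$. Then either $\supp W$ has one element, or $D$ is not of type III, $k=b$ and $\supp W=\{Y_{J_1},Y_{J_2}\}$.
\end{lemma}

\begin{proof}
Consider the orbit of $\overline W$ under a Borel subgroup in the Chow variety. Its closure contains a fixed point, which must be the cycle $\sum m_YY$. A section of an irreducible $k$-fold by a linear space of codimension $k-1$ is connected. So a general such section of $\sum m_YY$ is a limit of connected curves, and is connected.

Thus, if the support has more than one element, two of them, $Y_J$ and $Y_{J'}$, share a Schubert divisor. This means that $\Phi_J\setminus\{\theta_J\}=\Phi_{J'}\setminus\{\theta_{J'}\}$. Apply Remark \ref{rem:path} to a node of $J\setminus J'$ and to a node of $J'\setminus J$. We find that $J$ and $J'$ are paths of type A from $\alpha_0$ that differ only in the last node. Hence they are $J_1$ and $J_2$.
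\end{proof}

\begin{lemma}\label{lem:rigid}
If $\supp W=\{Y_J\}$ and $k\ge b$, then $W\in K_\C\cdot\fp_J^+$.
\end{lemma}

\begin{proof}
Since $Y_J$ is homogeneous, it suffices to show that $\overline W$ is a translate of $Y_J$. If $Y_J$ is not a linear space, this is Hong's theorem \cite{Hong} (see also \cite[Section 1.2]{RT}). It states that in an irreducible compact Hermitian symmetric space, other than an odd-dimensional quadric, an irreducible subvariety whose class is a multiple of that of a nonlinear smooth Schubert variety is a translate of it.

Assume that $Y_J$ is linear. Then $D$ is not of type III, and we may suppose that $J_1\subset J$ and $J_2\not\subset J$. Let $W'\subset W$ be a subspace of dimension $b$. The class $\sigma_2h^{k-b}$ vanishes on $Y_J$, hence on $\overline W$. By positivity the form $\sigma_2$ vanishes on $W'$, so $\supp W'=\{Y_{J_1}\}$.

Let $\pr:\fp^+\to\fp^+_{J_1\cup J_2}=\C^{2b}$ be the projection along the other root spaces. The map $\Lambda^b\pr$ sends $\Lambda_{Y_{J_1}}$ and $\Lambda_{Y_{J_2}}$ onto the two eigenspaces of the Hodge star in $\Lambda^b\C^{2b}$. For general $g\in K_\C$, the space $\pr(gW')$ is therefore a $b$-plane equal to its orthogonal. Consequently $\pr(gw)$ is isotropic for all $g\in K_\C$ and $w\in W$.

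The $K_\C$-orbits in $\fp^+$ are classified by the rank, and their closures are nested. The non-isotropic vectors of $\C^{2b}$ have rank two. So every nonzero $w\in W$ has rank one, that is, it is tangent to a line of $\check D$. It follows that $\overline W$ is a linear space of class $[Y_J]$. Since $\alpha_0$ is long, all such linear spaces are translates of $Y_J$ \cite{LM}.
\end{proof}

\subsection{Line subbundles of automorphic bundles}
Let $V_\mu$ be the bundle on $X$ associated with the irreducible $K$-module of lowest weight $\mu$. For instance, $c_1(V_{-\varpi_0})=h$.

\begin{lemma}\label{lem:dirac}
Let $M\subset V_\mu$ be a line subbundle with $c_1(M)=dh$. If $\mu-\theta_J$ is antidominant for $K$, then
\[
d\le-\langle\mu,\theta_J^\vee\rangle-(\iota-\iota_J).
\]
\end{lemma}

\begin{proof}
Give $M$ a metric with curvature form $dh$. The inclusion $M\subset V_\mu$ is then a holomorphic automorphic form, with unitary multiplier, for the universal cover of $G$. It generates a unitary highest weight module. Take as positive roots those of $\Phi$ together with the negative compact roots. Their half sum is $\rho'=\iota\varpi_0-\rho$, and the highest weight of the module is $\Lambda=\mu+d\varpi_0$.

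As $-\theta_J$ is an extremal weight of $\fp^-$, the $K$-type of highest weight $\Lambda-\theta_J$ occurs in the tensor product of $\fp^-$ with the $K$-type of highest weight $\Lambda$. For such a $K$-type, Parthasarathy's inequality \cite{Par,EHW} states that $\|\Lambda-\theta_J+\rho'\|\ge\|\Lambda+\rho'\|$. Equivalently, $\langle\Lambda+\rho',\theta_J^\vee\rangle\le1$. We conclude using $\langle\varpi_0,\theta_J^\vee\rangle=1$ and $\langle\rho,\theta_J^\vee\rangle=\iota_J-1$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:2}}
Since $b_1(X)=0$ in higher rank, the line bundle $\det N^*$ is torsion. Passing to a cover, we may assume that it is generated by a holomorphic $m$-form $\omega$. As a section of $\Lambda^kT_X\otimes K_X$, the form $\omega$ is the Pl\"ucker vector of $F$. Its components $\omega_Y$ are holomorphic. The following statement is more precise than Theorem \ref{thm:2}.

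\begin{proposition}\label{prop:large}
If $k\ge b$, then $D$ is not of type III, $k=b$, and both components $\omega_{Y_{J_1}}$, $\omega_{Y_{J_2}}$ are nonzero.
\end{proposition}

\begin{proof}
Assume the contrary. By Corollary \ref{cor:holo}, and Lemma \ref{lem:conn} applied at a general point, $\omega$ has a single nonzero component $\omega_{Y_J}$. By Lemma \ref{lem:rigid}, $F$ defines a holomorphic reduction of the structure group $K_\C$ to the stabilizer of $\fp_J^+$. This is the parabolic subgroup that contains the negative Borel subgroup and is marked at the nodes of $\partial J$.

For a tuple $a=(a_j)_{j\in\partial J}$ of nonnegative integers, put $\mu(a)=-\sum a_j\varpi_j$. The lowest weight line is stable under this parabolic subgroup, so it defines a line subbundle $M_a\subset V_{\mu(a)}$. By Lemma \ref{lem:hodge}(1) we may write
\[
c_1(M_a)=-\lambda(a)h,\qquad\lambda(a)=\sum\lambda_ja_j .
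\]

\smallskip\noindent\textbf{Step 1.} \emph{Every $\lambda_j$ is positive.}
Let $J'$ be the component of $\alpha_0$ in $\Delta\setminus\{j\}$. Apply Lemma \ref{lem:dirac} to $J'$ and $\mu=-a_j\varpi_j$, with $a_j$ large. It gives $a_j\lambda_j\ge\iota-\iota_{J'}>0$.

\smallskip\noindent\textbf{Step 2.} \emph{Two weights coincide.}
For $j\in\partial J$, set
\[
a^0_j=-\sum_{\beta\in\Phi_J}\langle\beta,\alpha_j^\vee\rangle,\qquad a^1_j=-\langle\theta_J,\alpha_j^\vee\rangle .
\]
Each $\langle\beta,\alpha_j^\vee\rangle$ is nonpositive, so $a^0_j\ge a_j^1$. The line bundle $\det N^*$ has weight $-(\iota-\iota_J)\varpi_0+\mu(a^0)$, and its first Chern class is zero. Hence $\lambda(a^0)=\iota-\iota_J$. On the other hand, $\mu(a^1)-\theta_J$ is antidominant for $K$, so Lemma \ref{lem:dirac} gives $\lambda(a^1)\ge\iota-\iota_J$. By Step 1 we get $a^0=a^1$.

\smallskip\noindent\textbf{Step 3.} \emph{Conclusion.}
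The equality $a^0=a^1$ says that each node of $J$ adjacent to $\partial J$ occurs only in $\theta_J$. By Remark \ref{rem:path}, $J$ is a path of type A with $k$ nodes starting at $\alpha_0$, and only its last node is adjacent to $\partial J$. This is impossible for $k\ge b$. In type III there is no such path, and in the other types the path goes beyond the fork.
\end{proof}

\section{Proof of Theorem \ref{thm:1} outside type IV}\label{sec:small}

Let $F$ be a regular foliation, with $D$ not of type IV. By Lemma \ref{lem:hodge}(1) the class $\nu_1$ is a multiple of $h$, and $\nu_1^{m+1}=0$ by (B1). Hence $\nu_1=0$ and $c_1(F^*)=\iota h$. We take $\omega$ as above; by Theorem \ref{thm:2} we have $k\le b$.

From $s(N^*)=s(\Omega)\,c(F)$ and (B1) we get
\begin{equation}\label{eq:segre}
\sum_{i=0}^k(-1)^ic_i(F^*)\,s_{l-i}(\Omega)=0\qquad\text{for }m<l\le n .
\end{equation}

\subsection{The general case}

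\begin{lemma}\label{lem:nu}
If $1\le j\le k$ and $H^{j,j}(X)=A^j$, then $\nu_j=0$.
\end{lemma}

\begin{proof}
If $j<b$, then $\nu_j$ is a multiple of $h^j$. We have $h^j\wedge\omega\ne0$ by the hard Lefschetz theorem, so (B2) gives $\nu_j=0$. If $j=k=b$, write $\nu_b=x_1\sigma_1+x_2\sigma_2$ and $\omega_i=\omega_{Y_{J_i}}$. The integral $\int\nu_b\wedge\omega\wedge\overline{\omega_i}$ is a nonzero multiple of $x_i\|\omega_i\|^2$, and it vanishes by (B2). By Proposition \ref{prop:large}, $x_1=x_2=0$.
\end{proof}

\begin{proposition}\label{prop:hook}
The classes $\nu_1,\dots,\nu_k$ cannot all vanish.
\end{proposition}

\begin{proof}
For $k=1$, equation \eqref{eq:segre} gives $S_n=\iota S_{n-1}$, against Lemma \ref{lem:segre}.

Let $k\ge2$, and assume that $\nu_1=\dots=\nu_k=0$. Then $c_i(F^*)=c_i(\Omega)$ for $i\le k$. Consider the effective classes $H_{l,i}=s_{(l-i,1^i)}(\Omega)$. Pieri's rule gives $c_i(\Omega)s_{l-i}(\Omega)=H_{l,i}+H_{l,i-1}$, so \eqref{eq:segre} becomes $H_{l,k}=0$. We use this for $l=n-1$ and $l=n$. Since $H_{n,k+1}$ is a summand of $c_1(\Omega)H_{n-1,k}$, it vanishes as well. Hence
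\[
c_{k+1}(\Omega)\,s_{n-k-1}(\Omega)=H_{n,k+1}+H_{n,k}=0 .
\]
By Lemma \ref{lem:segre}(1), $c_{k+1}(\Omega)=0$. But Pieri's rule gives $\deg c_{k+1}(\Omega)c_1(\Omega)^{n-k-1}\ge\deg c_n(\Omega)$, and this is positive because $\check D$ has positive Euler characteristic.
\end{proof}

In view of Lemma \ref{lem:hodge}, only the following cases remain:
\[
\mathrm I_{2,q}\text{ and }\mathrm I_{3,3}\text{ with }k=2;\qquad \mathrm{II}_r\text{ with }k=3;\qquad \mathrm V\text{ with }k=4 .
\]
In each of them $\nu_j=0$ for $0<j<k$, by Lemma \ref{lem:nu}. We will use that $F^*$, as a quotient of $\Omega$, is Griffiths semipositive.

\subsection{Grassmannians}

\begin{proposition}
There is no regular foliation of rank two in type $\mathrm I_{3,3}$.
\end{proposition}

\begin{proof}
Suppose that $F^*$ has a torsion-free quotient of rank one and degree less than $\iota=6$. The kernel of the induced map from $\Omega$ then has ample determinant, by Lemma \ref{lem:hodge}(1), and this determinant embeds in $\Omega^{n-1}$. This contradicts Bogomolov's vanishing theorem \cite{Bog}. So $F^*$ is stable, and Bogomolov's inequality gives $\deg c_2(F^*)\ge9$.

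The duality automorphism of $\Gr(3,6)$ exchanges the two Schubert classes of codimension $7$, so $s_7(\Omega)=S_7h^7$. Equation \eqref{eq:segre} with $l=9$ then gives $6S_8\ge S_9+9S_7$. But $6S_8\le8S_7$ by Lemma \ref{lem:segre}(2), a contradiction.
\end{proof}

\begin{proposition}
There is no regular foliation of rank two in type $\mathrm I_{2,q}$, $q\ge3$.
\end{proposition}

\begin{proof}
Let $a,a'$ be the Chern roots of the dual tautological bundle of $\Gr(2,q+2)$. Then $h=a+a'$, and we put $\delta=(a-a')^2$. We have
\[
s(\Omega)=\frac{1-\delta}{(1-a)^{q+2}(1-a')^{q+2}},
\]
and the integral of a class $\varphi$ over $\Gr(2,q+2)$ is the coefficient of $(aa')^{q+1}$ in $-\delta\varphi/2$. Set $I(\varphi)=\int\varphi\,s(\Omega)\big/\int s(\Omega)$. Then $I(\varphi)$ is proportional to $(\ell\otimes\ell)(\varphi\,\delta(1-\delta))$, where
\[
\ell(f)=\operatorname{Res}_{a=0}\frac{f(a)\,da}{(a(1-a))^{q+2}} .
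\]
Put $\eta=2a-1$. Integration by parts gives $(2q+2-j)\,\ell(\eta^{j+1})=-j\,\ell(\eta^{j-1})$ for $j\ge0$. After normalizing $\ell(1)=1$, the odd moments up to degree $7$ vanish, and
\[
\ell(\eta^2)=\frac{-1}{2q+1},\quad\ell(\eta^4)=\frac{3}{(2q+1)(2q-1)},\quad\ell(\eta^6)=\frac{-15}{(2q+1)(2q-1)(2q-3)} .
\]
Substituting $h=1+(\eta+\eta')/2$ and $\delta=(\eta-\eta')^2/4$, we obtain
\[
I(h)=1,\quad I(h^2)=1+v,\quad I(h^3)=1+3v,\quad I(\delta)=I(h\delta)=u,
\]
where
\[
v=-\frac{4q-3}{2(4q-1)(2q-3)},\qquad u=-\frac{3(4q-5)}{2(4q-1)(2q-3)} .
\]

Let $xh^2+y\delta\in A^2$ be the class that has the same pairings with $A^{n-2}$ as $c_2(F^*)$. The form $c_2(F^*)$ is weakly positive \cite{Gri}, so it pairs nonnegatively with every Schubert class. On a plane contained in $\PP^q\subset\check D$ we have $\delta=h^2$. Hence $x+y\ge0$.

Equation \eqref{eq:segre} for $l=n$, and for $l=n-1$ multiplied by $h$, gives
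\[
1-(q+2)+x(1+v)+yu=0,\qquad 1-(q+2)(1+v)+x(1+3v)+yu=0 .
\]
Subtracting, we find $x=(q+2)/2$. Since $u<0$ and $v-u=2/(4q-1)$, the first equation yields
\[
q+1=x(1+v-u)+(x+y)u\le\frac{q+2}{2}\cdot\frac{4q+1}{4q-1},
\]
which is false for $q\ge3$.
\end{proof}

\subsection{Spinor varieties and the Cayley plane}

\begin{lemma}\label{lem:kadison}
A Griffiths semipositive bundle of rank $k$ on a compact K\"ahler manifold of dimension $n\ge2$ satisfies
\[
\int(c_1^2-2c_2)\,c_1^{n-2}\ \ge\ \frac{n-k^2}{k(n-1)}\int c_1^n .
\]
\end{lemma}

\begin{proof}
Let $\Theta$ be the normalized curvature. Adding a small multiple of a K\"ahler form and passing to the limit, we may assume that $\xi=\tr\Theta$ is positive definite. Use $\xi$ to identify $(1,1)$-forms at a point with $n\times n$ matrices. Then $\Psi(e)=\tr(\Theta e)$ is a positive unital map between matrix algebras. Kadison's inequality \cite{Kad} gives $\Psi(e)^2\le\Psi(e^2)$ for Hermitian $e$.

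Let $(e_i)$ be an orthonormal basis of the Hermitian $k\times k$ matrices, with $e_1=\mathrm{Id}/\sqrt k$. Then $\sum e_i^2=k\,\mathrm{Id}$, and so
\[
n(n-1)\,\frac{\tr(\Theta\wedge\Theta)\,\xi^{n-2}}{\xi^n}=\sum_i\Big((\tr\Psi(e_i))^2-\tr\big(\Psi(e_i)^2\big)\Big)\ge\frac{n^2}{k}-kn .\qedhere
\]
\end{proof}

We denote by $\pi_j$ the $j$-th power sum of the Chern roots of $T_{\check D}$. In type $\mathrm{II}_r$ we have $T_{\check D}=\Lambda^2U$, where $U$ has rank $r$ and satisfies
\[
c_1(U)=2h,\qquad \ch U+\ch U^*=2r,\qquad c_r(U)=0 .
\]
In particular $\pi_2=4h^2$.

\begin{proposition}
There is no regular foliation of rank three in type $\mathrm{II}_r$, $r\ge6$.
\end{proposition}

\begin{proof}
Since $\nu_1=\nu_2=0$, the bundle $F^*$ has $c_1=(2r-2)h$ and $c_1^2-2c_2=4h^2$. As $n\ge15$, Lemma \ref{lem:kadison} gives $(r-1)^{-2}\ge(n-9)/(3n-3)\ge1/7$, which is false.
\end{proof}

For the last two cases we need some Chern classes. Put $y=\pi_b$, and number $J_1,J_2$ so that $Y_{J_2}$ is a maximal linear space.

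In type $\mathrm{II}_5$, the relations satisfied by $U$ give
\[
(\pi_1,\dots,\pi_5)=\big(8h,\ 4h^2,\ y,\ 8hy,\ \tfrac{44}3h^5+\tfrac{110}3h^2y\big).
\]
Restricting to the two spaces $Y_{J_i}$ gives $y=2\sigma_1-4\sigma_2$. By Newton's formulas,
\begin{equation}\label{eq:II}
c_2=30h^2,\quad c_4=h(110\sigma_1+106\sigma_2),\quad c_5=h^2(124\sigma_1+116\sigma_2).
\end{equation}

In type V, the bundle $T_{\check D}(-3/4)$ is formally a half-spin bundle of an orthogonal bundle $E$ of rank $10$. The trivial bundle of rank $27$ has a filtration with quotients $\cO(-1)$, $T_{\check D}(-1)$ and $E(1/2)$. Comparing Chern characters gives
\[
(\pi_1,\dots,\pi_6)=\big(12h,\ 6h^2,\ 0,\ y,\ 27h^5+\tfrac{15}2hy,\ 126h^6+30h^2y\big).
\]
On $\PP^5\supset Y_{J_1}$ we have $\ch T_{\check D}=21e^h-6e^{2h}+e^{3h}$, so $y=6h^4$ there. The normal bundle of the quadric $Y_{J_1\cup J_2}$ is a spinor bundle, and it follows that the mean of the values of $y$ on $Y_{J_1}$ and $Y_{J_2}$ is $-6$. Thus $y=6\sigma_1-18\sigma_2$, and
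\begin{equation}\label{eq:V}
c_2=69h^2,\quad c_5=h(1260\sigma_1+1296\sigma_2),\quad c_6=h^2(1893\sigma_1+1995\sigma_2).
\end{equation}

\begin{proposition}
There is no regular foliation of rank $k=b$ in types $\mathrm{II}_5$ and $\mathrm V$.
\end{proposition}

\begin{proof}
Write $c_2(\Omega)=\gamma h^2$. Since $\nu_j=0$ for $0<j<k$, Whitney's formula gives
\[
c_{k+1}(\Omega)=\nu_{k+1}+\iota h\nu_k,\qquad c_{k+2}(\Omega)=\nu_{k+2}+\iota h\nu_{k+1}+\gamma h^2\nu_k .
\]
Eliminating $\nu_k$, we obtain the class
\[
z:=\gamma h\,c_{k+1}(\Omega)-\iota\,c_{k+2}(\Omega)=(\gamma-\iota^2)h\nu_{k+1}-\iota\nu_{k+2}.
\]
In type $\mathrm{II}_5$ we have $m=7$, so (B1) gives $z^2=0$. In type V we have $m=12$, so (B1) gives $c_5(\Omega)^2z=0$. Both products have degree $n$.

By \eqref{eq:II} and \eqref{eq:V}, each of $c_{k+1}(\Omega)$ and $z$ is a power of $h$ times a combination of $\sigma_1,\sigma_2$ with positive coefficients. So each is a positive multiple of a power of $h$ plus an effective class. Both products are therefore positive, a contradiction.
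\end{proof}

This proves Theorem \ref{thm:1} outside type IV.

\section{Domains of type IV}\label{sec:quad}

In type IV the space $H^{1,1}(X)$ may be large, and we argue differently. We bound the degree of $F^*$ from below, and then compute it exactly.

\begin{proposition}\label{prop:lower}
In type $\mathrm{IV}_n$, every subbundle $F\subset T_X$ of rank $0<k<n$ satisfies $\deg F^*\ge k+2km/n$.
\end{proposition}

\begin{proof}
Choose a local unitary frame $e_1,\dots,e_n$ of $T_X$ in which the invariant conformal structure is the standard quadratic form. On $\Lambda^\bullet T_X$, let $\varepsilon_i$ be exterior multiplication by $e_i$ and let $\varepsilon_i^*$ be its adjoint. Put $L_{ij}=\varepsilon_i\varepsilon_j^*-\varepsilon_j\varepsilon_i^*$. In the normalization given by $h$, the curvature of $T_X$ is
\[
[\nabla_i,\nabla_{\bar j}]\,e_l=-\delta_{ij}e_l-\delta_{lj}e_i+\delta_{il}e_j .
\]

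Give $\det F^*$ a metric with harmonic curvature $(\gamma_{ij})$; its trace is $n\deg F^*$. By \cite{VZ}, a primitive harmonic $(1,1)$-form takes values in the Cartan product of $\fp^+$ and $\fp^-$. This consists of the traceless symmetric matrices, so $\gamma_{ij}=\gamma_{ji}$.

The inclusion $F\subset T_X$ gives a nonzero holomorphic section $\tau$ of $\Lambda^kT_X\otimes\det F^*$. The curvature of this bundle is $\gamma_{ij}-k\delta_{ij}-L_{ij}$. We have $\varepsilon_j^*\varepsilon_i+\varepsilon_j\varepsilon_i^*=\delta_{ij}-L_{ij}$, and $\sum_{i,j} L_{ij}^2=-2km$ on $\Lambda^kT_X$. Integration by parts gives
\begin{align*}
\Big\|\sum_i\varepsilon_i\nabla_i\tau\Big\|^2+\Big\|\sum_i\varepsilon_i^*\nabla_i\tau\Big\|^2
&=\int_X\sum_{i,j}\big\langle(\delta_{ij}-L_{ij})(\gamma_{ij}-k\delta_{ij}-L_{ij})\tau,\tau\big\rangle\\
&=\big(n(\deg F^*-k)-2km\big)\|\tau\|^2 ,
\end{align*}
where we used that $L_{ij}$ is skew in $i,j$. The left side is nonnegative.
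\end{proof}

\begin{proposition}\label{prop:exact}
In type $\mathrm{IV}_n$, a regular foliation of rank $k$ satisfies
\[
\deg F^*=k+\frac{2\kappa m}{2\kappa+m+1},\qquad\text{where }\kappa=\lfloor k/2\rfloor .
\]
\end{proposition}

\begin{proof}
Let $f(z)$ and $g(z)$ be the polynomials whose $j$-th coefficients are the degrees of the $(j,j)$-components of $c(F^*)$ and $c(N^*)^{-1}$, respectively. Then $f$ has degree at most $k$, and $g$ has degree at most $m$ by (B1). Since $c(\Omega)=(1+h)^{n+2}/(1+2h)$, we have
\[
f(z)\equiv g(z)\,\frac{(1+z)^{n+2}}{1+2z}\pmod{z^{n+1}} .
\]
Substitute $z=w/(1-w)$, and put $\tilde f=(1-w)^kf$ and $\tilde g=(1-w)^mg$. These are polynomials in $w$ of degrees at most $k$ and $m$, and they satisfy
\[
\tilde f=1+(\deg F^*-k)\,w+\cdots,\qquad \tilde f\cdot(1+w)(1-w)^{2m+1}\equiv\tilde g\pmod{w^{n+1}} .
\]
So the coefficients of $w^{m+1},\dots,w^{m+k}$ in $\tilde f\cdot(1+w)(1-w)^{2m+1}$ vanish.

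For $w=e^{it}$, the function $w^{-m-1}(1+w)(1-w)^{2m+1}$ is a constant multiple of $\sin t\,\sin^{2m}(t/2)$. On real polynomials, define the pairing
\[
B(\varphi,\psi)=\int_0^{2\pi}\varphi(e^{it})\,\psi(e^{-it})\,\sin t\,\sin^{2m}(t/2)\,dt .
\]
Our conditions become
\begin{equation}\label{eq:orth}
B(\tilde f,w^j)=0\qquad\text{for }0\le j<k .
\end{equation}

We claim that $B$ is nondegenerate on the polynomials of degree less than $2l$, for every $l$. Such polynomials correspond bijectively to pairs $(C,S)$ of real polynomials of degree less than $l$, by
\[
e^{-i(l-1/2)t}\varphi(e^{it})=\cos(t/2)\,C(\cos t)+i\sin(t/2)\,S(\cos t).
\]
The pairing of $(C,S)$ with $(S,-C)$ is a nonzero multiple of $\int(C^2+S^2)\sin^2t\,\sin^{2m}(t/2)\,dt$, which proves the claim. Take $2l=k$ or $2l=k+1$. It follows that the $k$ conditions \eqref{eq:orth} are independent on polynomials of degree at most $k$, so they determine $\tilde f$ up to a scalar.

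Let $x_1,\dots,x_\kappa$ be the zeros of the Jacobi polynomial $R$ of degree $\kappa$ for the weight $(1-x)^{m+1/2}(1+x)^{1/2}$. Put $\varphi=\prod(w^2-2x_iw+1)$, so that $\varphi(e^{it})$ is a multiple of $e^{i\kappa t}R(\cos t)$. For $0\le j\le2\kappa$, the function $\sin((\kappa-j)t)/\sin t$ is a polynomial in $\cos t$ of degree less than $\kappa$. By the orthogonality of $R$ we get $B(\varphi,w^j)=0$ for these $j$. Hence $\tilde f=\varphi$.

For the weight $(1-x)^\alpha(1+x)^\beta$, the zeros of the Jacobi polynomial add up to $\kappa(\beta-\alpha)/(2\kappa+\alpha+\beta)$ (see \cite[Chapter IV]{Sze}). Therefore
\[
\deg F^*-k=-2\sum x_i=\frac{2\kappa m}{2\kappa+m+1}.\qedhere
\]
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{thm:1}]
For a regular foliation in type $\mathrm{IV}_n$, Propositions \ref{prop:lower} and \ref{prop:exact} give
\[
\frac{2km}{n}\le\frac{2\kappa m}{2\kappa+m+1}\le\frac{km}{n+1},
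\]
which is impossible. The other types were treated in Section \ref{sec:small}.
\end{proof}

\end{document}
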